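\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\Av}{\mathsf A}
\newcommand{\Me}{\mathsf M}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
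\newcommand{\Supp}{\operatorname{Supp}}

\title[Vojta's abc inequality for holomorphic discs]{Vojta's general abc inequality for holomorphic discs and cases of orbifold Kobayashi hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guo and Wang proved a second main theorem of level one for entire curves in $\PP^2$ that are highly ramified over the coordinate lines, and Ru and Wang extended it to $\PP^n$. We prove this theorem for holomorphic discs in $\PP^n$, at every radius and with constants independent of the disc. The only initial datum in the error term is the logarithm of the distance from the centre to a fixed hypersurface, and its order is optimal. A counting term replaces the ramification hypothesis. As an application, every variety of log general type that is generically finite over $\GG_m^n$ and has dimension $n$ is Kobayashi hyperbolic modulo a proper subvariety, as Lang conjectured. The same holds for the associated orbifolds with large multiplicities.
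\end{abstract}

\maketitle

\section{Introduction}

Lang \cite{Lang} conjectured that a variety of general type is Kobayashi hyperbolic modulo a proper Zariski closed subset. This statement about holomorphic discs implies the strong Green--Griffiths--Lang conjecture about entire curves. It has a version for Campana's orbifolds \cite{Campana}. Let $X$ be a smooth complex projective variety with a Hermitian metric, and let $\Delta=\sum_i(1-m_i^{-1})D_i$, where the $D_i$ are distinct prime divisors and $m_i\in\mathbb Q_{>1}\cup\{\infty\}$. An \emph{orbifold disc} in $(X,\Delta)$ is a holomorphic map $f$ from the unit disc to $X$, with image not in $\Supp\Delta$, such that $\ord_zf^*D_i\ge m_i$ whenever $f(z)\in D_i$.

\begin{conjecture}[Lang, Campana]
Suppose that $\Supp\Delta$ has simple normal crossings and $K_X+\Delta$ is big. Then the Kobayashi pseudo-metric defined by orbifold discs is nondegenerate outside a proper Zariski closed subset of $X$.
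\end{conjecture}

For the complement of $n+2$ hyperplanes in general position in $\PP^n$, this goes back to Bloch \cite{Bloch} and Cartan \cite{Cartan}; see \cite{KK}. Yamanoi proved it for subvarieties of abelian and semi-abelian varieties \cite{Y19,Y23}. For ramified covers of tori and the associated orbifolds, the degeneracy of \emph{entire} curves is known from \cite{NWY07,GW,RW}. Such results do not bound discs, because the entire curve given by Brody's lemma may lie in the exceptional set.

Our first purpose is to prove the conjecture in these cases. We say that $(X,\Delta)$ \emph{satisfies Landau's estimate modulo $Z$} if there is a constant $C$ such that
\[
\|f'(0)\|\le C\dist(f(0),Z)^{-C}
\]
for every orbifold disc with $f(0)\notin Z$. The Kobayashi--Royden pseudo-metric then has a positive lower bound near each point outside $Z$. Let $H_0,\dots,H_n$ be the coordinate hyperplanes of $\PP^n$ and put $H=\sum H_i$. A hypersurface is in general position with them when it contains none of the $n+1$ coordinate points.

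\begin{theorem}\label{orbP}
Let $\Delta_0\ne0$ be an orbifold divisor on $\PP^n$ whose support is in general position with the $H_i$. There are an integer $\ell$ and a proper Zariski closed set $Z$ such that $(\PP^n,\Delta_0+\sum_i(1-m_i^{-1})H_i)$ satisfies Landau's estimate modulo $Z$ whenever all $m_i\ge\ell$.
\end{theorem}

\begin{theorem}\label{orbX}
Let $X$ be smooth and projective of dimension $n$. Let $D_0$ be a reduced divisor such that $X\setminus D_0$ carries $n$ algebraically independent invertible regular functions. Let $\Delta_0$ be an orbifold divisor, possibly zero, with no component in $D_0$. Assume that $D_0+\Supp\Delta_0$ has simple normal crossings and that $K_X+D_0+\Delta_0$ is big. Then there are an integer $\ell$ and a proper Zariski closed set $Z$ such that $(X,\Delta_0+(1-\ell^{-1})D_0)$ satisfies Landau's estimate modulo $Z$.
\end{theorem}

\begin{remark}
In particular, Lang's conjecture holds for every smooth variety of log general type with a dominant generically finite morphism to $\GG_m^n$. An example is the complement in $\PP^n$ of a simple normal crossing divisor with $n+1$ components and degree at least $n+2$.
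\end{remark}

Both results come from the following main theorem. Put $\Lambda_Z(x)=1+\log^+(1/\dist(x,Z))$.

\begin{theorem}\label{main}
Let $G\in\CC[x_0,\dots,x_n]$ be a nonconstant homogeneous polynomial without repeated factors, such that $D_G=[G=0]$ is in general position with the $H_i$. For every $\epsilon>0$ there are a constant $C$ and a proper Zariski closed set $Z\subset\PP^n$ with the following property. Let $0<r<R$, and let $f$ be a holomorphic map from a neighbourhood of $\{|z|\le R\}$ to $\PP^n$ with $f(0)\notin Z$. Then
\begin{itemize}
\item[\rm(i)] $N_f(D_G,r)-N_f^{(1)}(D_G,r)\le\epsilon T_f(r)+C\cE_f(r,R)$, and
\item[\rm(ii)] $N_f^{(1)}(D_G,r)\ge(\deg G-\epsilon)T_f(r)-C\cE_f(r,R)$,
\end{itemize}
where
\begin{equation}\label{err}
\cE_f(r,R)=N_f^{(1)}(H,R)+\Lambda_Z(f(0))+\log^+T_f(R)+\log\frac R{R-r}.
\end{equation}
Furthermore, $Z$ is the union of $H$, $D_G$ and finitely many hypersurfaces, each invariant under a subtorus of $\GG_m^n$ of positive dimension.
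\end{theorem}

Apply this to an entire curve with large multiplicities along the $H_i$. We recover the inequalities of Guo and Wang \cite[Theorem 1.4]{GW} for $n=2$ and of Ru and Wang \cite[Main Theorem]{RW} for all $n$. For $n=2$ the additional curves in $Z$ are closures of translates of subtori, as in \cite{GW}. The term $\Lambda_Z$ cannot be replaced by $o(\Lambda_Z)$. These points are checked in Section \ref{remarks}.

Assertion (ii) is a form, for discs, of Vojta's general abc conjecture \cite{Vojta}. It extends to arbitrary pairs lying over a torus, with no general position hypothesis on the branch locus.

\begin{theorem}\label{pairs}
Let $X$ and $D_0$ be as in the first two sentences of Theorem \ref{orbX}, let $D\ge D_0$ be a simple normal crossing divisor, and let $A$ be ample. For every $\epsilon>0$ there are $C$ and a proper Zariski closed set $Z\subset X$ such that
\[
T_{K_X+D,f}(r)\le N_f^{(1)}(D,r)+\epsilon T_{A,f}(r)+C\cE_f(r,R)
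\]
for all $0<r<R$ and all maps $f$ into $X$ that are holomorphic near $\{|z|\le R\}$ and have $f(0)\notin Z$. Here $\cE_f$ is given by \eqref{err} with $D_0$ and $T_{A,f}$ in place of $H$ and $T_f$.
\end{theorem}

For entire curves, truncation at level one is known on abelian and semi-abelian varieties \cite{Y04,NWY08} and in the ramified toric case \cite{GW,RW}. Recently B.~Guo, Hou and Xie obtained the Green--Griffiths--Lang conjecture and Vojta's inequality for entire curves on all surfaces \cite{GHX1,GHX2}. In these second main theorems the exceptional radii depend on the curve. Our contribution is uniformity in the map, in every dimension. There are two limitations. Vojta's conjecture predicts the coefficient $1$ for the counting function of $H$ as well, whereas we obtain a constant. Also, unlike those of \cite{GW,RW}, our constants are not effective.

We now describe the proof. As in Corvaja--Zannier \cite{CZ} and \cite{GW}, a multiple zero of $G(f)$ is viewed as a common zero of $G$ and its derivative. We count such zeros with auxiliary polynomials that vanish to high order along jets, an idea of Yamanoi \cite{Y04}. For an entire curve one then asks whether a certain differential polynomial vanishes identically. On a disc it may be nonzero but extremely small at the centre, and its logarithm ruins the estimate.

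To avoid this, we reformulate the theorem as the existence of a subharmonic function close to a given function. The differential polynomials whose logarithms are admissible errors form a radical differential ideal. Where the jet of $f$ is very close to a component of the zero set of this ideal, we build a better subharmonic function and glue it in. This enlarges the ideal, so by the Ritt--Raudenbush theorem we reach the unit ideal.

Section \ref{prelim} collects background. Section \ref{discs} normalizes the logarithmic derivatives of a disc. Section \ref{gcd} contains the local construction, which takes the place of a GCD theorem. Theorem \ref{main} is proved in Section \ref{proofmain}, and the other theorems in Section \ref{others}.

\section{Preliminaries}\label{prelim}

Constants $C$ and implied constants never depend on the map, the radii or the point.

\subsection{Nevanlinna theory on a disc}
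For a line bundle $L$ with a smooth metric, put $T_{L,f}(r)=\int_0^r\frac{dt}t\int_{|z|<t}f^*c_1(L)$. Ample bundles are given positive curvature. For a map to $\PP^n$ with reduced representation $\mathbf f=(f_0,\dots,f_n)$, we use
\[
T_f(r)=\int_0^{2\pi}\log\|\mathbf f(re^{i\theta})\|\frac{d\theta}{2\pi}-\log\|\mathbf f(0)\|.
\]
Let $E$ be an effective divisor with Weil function $\lambda_E\ge0$, and let $f(0)\notin E$. We write $m_f(E,r)$ for the mean of $\lambda_E\circ f$ on $|z|=r$, and $N_f(E,r)=\sum_{|z|<r}\ord_z(f^*E)\log(r/|z|)$. In $N_f^{(1)}$ each point counts once. The first main theorem is
\begin{equation}\label{fmt}
m_f(E,r)+N_f(E,r)=T_{E,f}(r)+\lambda_E(f(0))+O(1).
\end{equation}
If $\Supp E\subset Z$, then $\lambda_E\le C\Lambda_Z$ by the \L ojasiewicz inequality.

We may choose $\mathbf f$ with norm $1$ on $|z|=r$. Then $\|\mathbf f(0)\|=e^{-T_f(r)}$, and Cauchy's estimate gives
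\begin{equation}\label{deriv}
\|f'(0)\|\le Cr^{-1}e^{T_f(r)}.
\end{equation}

\subsection{Subharmonic functions}
The constant $-\infty$ counts as subharmonic. We use the following gluing theorem \cite[Theorem 2.4.5]{Ransford}. Let $v$ be subharmonic on $Y$, and let $v_1$ be subharmonic on an open set $\Omega\subset Y$. Suppose that $\limsup_{z\to\zeta}v_1(z)\le v(\zeta)$ at every boundary point $\zeta$ of $\Omega$ in $Y$. Then the function equal to $\max(v,v_1)$ on $\Omega$ and to $v$ elsewhere is subharmonic.

\begin{lemma}\label{onevar}
Let $F$ be holomorphic near $|t|\le1$, with $|F|\le1$ there. Suppose that $|F^{(j)}(0)|/j!\ge\eta>0$ for some $j\le J$.
\begin{itemize}
\item[\rm(a)] For $0<\tau\le1$, the mean of $\log|F|$ on $|t|=\tau$ is at least $3\log(\eta(\tau/2)^J)$.
\item[\rm(b)] If $\tau<2^{-J-1}\eta$, then $F$ has at most $J$ zeros in $|t|\le\tau$, counted with multiplicity.
\end{itemize}
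\end{lemma}
\begin{proof}
By Cauchy's estimate, $|F|\ge\eta(\tau/2)^J$ at some point with $|t|=\tau/2$. The Poisson kernel of $|t|<\tau$ at this point is at least $1/3$, and $\log|F|\le0$. This gives (a). If $F$ has $J+1$ zeros in $|t|\le\tau$, Schwarz's lemma gives $|F|\le(2\tau)^{J+1}$ on $|t|=\tau$. Hence $\eta\tau^J\le(2\tau)^{J+1}$, which gives (b).
\end{proof}

\subsection{Differential ideals and valuations}

\begin{theorem}[{Ritt--Raudenbush, \cite[Chapter VII]{Kap}}]\label{RR}
In a ring of differential polynomials in finitely many variables over a field of characteristic zero, radical differential ideals satisfy the ascending chain condition. Each of them is a finite intersection of prime differential ideals.
\end{theorem}

The next fact about Abhyankar valuations is standard. We include a proof.

\begin{lemma}\label{logbasis}
Let $X$ be smooth and projective of dimension $d$ over an algebraically closed field $\FF$ of characteristic zero. Let $D$ be a simple normal crossing divisor, and let $\xi_1,\dots,\xi_d$ be units on $X\setminus D$. Let $v$ be a valuation of $\FF(X)/\FF$ that is \emph{monomial}, meaning that
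\[
v\Big(\sum c_i\xi^i\Big)=\min\{v(\xi^i):c_i\ne0\}
\]
for every nonzero Laurent polynomial. Then the forms $d\xi_j/\xi_j$ are a basis of $\Omega_X^1(\log D)$ at the centre of $v$.
\end{lemma}
\begin{proof}
Let $o$ be the centre, and let $z_1,\dots,z_b$ be local equations of the components of $D$ through $o$. Write $\xi^i$ as a unit times $z^{\alpha(i)}$, where $\alpha:\ZZ^d\to\ZZ^b$ is linear. A nonzero Laurent polynomial with exponents in $\ker\alpha$ is regular at $o$ and has value $0$, so its residue in $\FF(o)$ is nonzero. Therefore
\[
d-b\le\operatorname{rank}\ker\alpha\le\operatorname{trdeg}\FF(o)\le d-b.
\]
Thus $o$ is a generic point of $\{z_1=\dots=z_b=0\}$, the map $\alpha$ has rank $b$, and a basis of $\ker\alpha$ gives a transcendence basis of $\FF(o)$. The fibre of $\Omega^1_X(\log D)$ at $o$ maps onto $\FF(o)^b$ by residues, with kernel $\Omega^1_{\FF(o)/\FF}$. The span of our forms contains this kernel and maps onto $\FF(o)^b$. Nakayama's lemma finishes the proof.
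\end{proof}

\section{Discs with bounded logarithmic derivatives}\label{discs}

In Sections \ref{discs}--\ref{proofmain}, $G$ is any squarefree Laurent polynomial in $x_1,\dots,x_n$ that is not a monomial. We fix a countable algebraically closed field $\FF\subset\CC$ containing its coefficients.

\subsection{A vector field on the disc}

\begin{definition}
A \emph{datum} consists of a disc $\{|z|<r_1\}$ with $r_1\le1$, a number $0<\delta\le1/100$, a holomorphic function $\beta$ on the disc with finite zero set $S$, and a holomorphic map $u=(u_1,\dots,u_n)$ from the complement of $S$ to $\GG_m^n$. We require that
\[
|\beta|\le\delta,\qquad|\beta'|\le1/100,\qquad|\beta u_i'/u_i|\le1,
\]
and that $G(u)$ has at most $\delta^{-1/2}$ distinct zeros. We put
\[
Y_c=\{|z|<r_1-c\delta\}\setminus S,\qquad\lambda_\beta=\log(1/|\beta|)\ge1.
\]
\end{definition}

\begin{lemma}\label{datum}
Fix $c\ge1$ and a proper Zariski closed set $Z\supset H\cup\{G=0\}$. Let $f$ be a map to $\PP^n$, holomorphic near $|z|\le1$, with $f(0)\notin Z$, and let $1/2\le r<1$. There is a datum with $u_i=f_i/f_0$ and $S=f^{-1}(H)\cap\{|z|<r_1\}$ such that $r<r_1-c\delta$ and $\lambda_\beta(0)\le C\cE_f(r,1)$.
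\end{lemma}
\begin{proof}
Put $h=(1-r)/4$, $r_1=r+h$, $r_2=r+2h$ and $L=T_f(1)+\Lambda_Z(f(0))$. With $\lambda_H\circ f=\log(\|\mathbf f\|^{n+1}/|f_0\cdots f_n|)$ we have
\begin{equation}\label{logu}
\big|\log|u_i|\big|\le\lambda_H\circ f.
\end{equation}
By \eqref{fmt}, the mean of $|\log|u_i||$ on $|z|=r_2$ is at most $CL$. Also by \eqref{fmt}, $f_0\cdots f_n$ and $G(u)$ have at most $CL/h$ zeros in $|z|\le r_2$, with multiplicity. Differentiating the Poisson--Jensen formula gives, for $|z|\le r_1$,
\[
\Big|\frac{u_i'}{u_i}(z)\Big|\le\frac{CL}{h^2}+\sum_{|a|<r_2}|\ord_au_i|\Big(\frac1{|z-a|}+\frac1h\Big).
\]
Let $\mathsf B$ be the Blaschke product of the unit disc with simple zeros at the points of $f^{-1}(H)$ in $|z|<r_2$. For each such point $a$ and $|z|\le r_1$, we have $|\mathsf B(z)/(z-a)|\le1/h$. Hence $|\mathsf Bu_i'/u_i|\le CL/h^2$ there. Also $|\mathsf B'|\le1/h$. Take $\beta=\delta\mathsf B$, where $\delta$ is a sufficiently small constant times $h^2/L^2$. Then $\lambda_\beta(0)\le N_f^{(1)}(H,1)+\log(1/\delta)$.
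\end{proof}

Given a datum, let $\phi_t$ be the complex flow of $\beta\,d/dz$. For $z\in Y_c$ and $|t|\le c$, the point $\phi_t(z)$ is defined and lies in $Y_{c-|t|}$. For $|t|\le10$ we have
\[
|\beta(\phi_tz)/\beta(z)-1|\le e^{1/10}-1<1/9,
\]
so $t\mapsto\phi_t(z)$ is injective. In this coordinate the flow is translation.

Put $B(z,\tau)=\{\phi_t(z):|t|<\tau\}$. Let $\Me_\tau v(z)$ and $\Av_\tau v(z)$ be the means of $v(\phi_tz)$ over the circle $|t|=\tau$ and the disc $|t|<\tau$. Both operations preserve subharmonicity. If $v$ has Riesz measure $\mu$ and $\tau\le2$, then on $Y_{10}$ the function $\Av_\tau v$ is continuous, and its Riesz measure has density
\begin{equation}\label{density}
\mu(B(z,\tau))/(\pi\tau^2)
\end{equation}
in the flow coordinate.

Let $p$ be the monic polynomial with a simple zero at each zero of $G(u)$. The function that we shall approximate by subharmonic functions is
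\[
\Theta=\Av_1\log|p|-\log\|G\|,\qquad\text{where }\Big\|\sum c_ix^i\Big\|=\sum|c_i||u^i|.
\]
If $\gamma:\mathbb R^n\to\mathbb R$ is convex, with Lipschitz constant $\Lip\gamma$ for the maximum norm, we also write $\gamma$ for the subharmonic function $\gamma(\log|u_1|,\dots,\log|u_n|)$.

\begin{lemma}\label{lip}
For $z\in Y_{20}$ and $|t|\le\delta$ we have $(\Theta+\gamma)(\phi_tz)=(\Theta+\gamma)(z)+O(1)$.
\end{lemma}
\begin{proof}
The functions $\log|u_i|$ are $1$-Lipschitz along the flow, which deals with $\gamma$ and $\log\|G\|$. For a zero $e$ of $p$ and $z\in Y_{10}$, put $F(t)=(\phi_t(z)-e)/\beta(z)$. The gradient of $\Av_1\log|\cdot-e|$ at $z$, in the flow coordinate, is at most the mean of $|F'/F|$ over $|t|<1$. This is bounded by an absolute constant, because $F$ is injective and $|F'-1|<1/9$. Finally, $\delta\deg p\le1$.
\end{proof}

\subsection{Polynomials in the logarithmic derivatives}
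Let $\cR=\FF[y_{ij}:1\le i\le n,\ j\ge0]$. Define a derivation of $\cR[x_1^{\pm1},\dots,x_n^{\pm1}]$ over $\FF$ by $\partial y_{ij}=y_{i,j+1}$ and $\partial x_i=y_{i0}x_i$. On a datum we evaluate $x_i$ as $u_i$ and $\partial$ as $\beta\,d/dz$. Cauchy's estimate in $t$ gives $|y_{ij}|\le j!$ on $Y_1$.

For a nonzero element $s$ of this ring, define $\|s\|$ by replacing each coefficient by its modulus, $y_{ij}$ by $j!$, and $x_i$ by $|u_i|$. For $s\in\cR$ this is a constant. On $Y_1$ put
\[
\lambda_s=\log\frac{\|s\|}{|s|}\ge0,\qquad\lambda_s^J=\log^+\frac{\|s\|}{\max_{j\le J}|\partial^js|}\le\lambda_s.
\]
Newton polytopes add under multiplication, so $\lambda_{ss'}=\lambda_s+\lambda_{s'}+O(1)$. The functions $\log\|s\|$ and $e^{-\lambda_s}$ are Lipschitz along the flow, with constants depending only on $s$. Lemma \ref{onevar}(a), applied to $s(\phi_tz)/(C\|s\|(z))$, gives
\begin{equation}\label{mean}
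\Me_\tau\lambda_s\le3\lambda_s^J+3J\log(1/\tau)+O(1)\qquad\text{on $Y_{10}$, for $0<\tau\le1$.}
\end{equation}

\subsection{Neighbourhoods of a prime differential ideal}
Fix a prime differential ideal $\fp\subset\cR$, and let $\cK$ be the fraction field of $\cR/\fp$. For $i\in\ZZ^n$ write $y(i)=\partial(x^i)/x^i\in\cR$. The set
\[
\Gamma=\{i\in\ZZ^n:Ny(i)=\partial g/g\text{ in $\cK$ for some }N\ge1,\ g\in\cK^*\}
\]
is a saturated subgroup of $\ZZ^n$. A \emph{gauge} is an expression
\[
\rho=\Big(|\beta|\prod_{s\in\mathfrak u}e^{-\lambda_s}\Big)^L,
\]
where $\mathfrak u$ is a finite subset of $(\cR\setminus\fp)\cup(\FF[\Gamma]\setminus\{0\})$. We require the positive integer $L$ to be so large that $\rho$ is $1$-Lipschitz along the flow for every datum. This holds for all large $L$, since the base is Lipschitz and at most $1/100$. There are countably many gauges, and any positive constant times a product of gauges is bounded below by a gauge.

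For a finite set $\fa\subset\fp\setminus\{0\}$, put $|\fa|=\max_{a\in\fa}e^{-\lambda_a}$, with $|\emptyset|=0$. By Cauchy's estimate, $|\fa|$ is $1$-Lipschitz along the flow on $Y_2$. Put
\[
\Omega(\rho,\fa)=\{z\in Y_1:|\fa|(z)<\rho(z)\}.
\]
This open set shrinks when we decrease $\rho$ or enlarge $\fa$. Gauges and sets $\fa$ are always chosen independently of the datum.

The next lemma says that near $\fp$ the monomials with exponents in $\Gamma$ behave like small functions.

\begin{lemma}\label{slow}
\begin{itemize}
\item[\rm(a)] Let $I\subset\Gamma$ be finite and nonempty. There are a gauge $\rho_1$ with $\mathfrak u\subset\cR$ and a set $\fa$ such that, for every datum, some subharmonic function $h$ on $\Omega(\rho_1,\fa)$ satisfies
\[
C\log\rho_1\le h+\log\sum_{i\in I}|u^i|\le0.
\]
\item[\rm(b)] For every gauge $\rho$ there are a gauge $\rho'\le\rho$ and a set $\fa$ such that, for every datum, some subharmonic function $w$ on $Y_1$ satisfies
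\[
\log\rho'\le w\le\log\max(\rho,|\fa|).
\]
The gauge $\rho'$ uses only elements of $\cR$ and elements used in $\rho$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Choose $N\ge1$ and $U_i,V_i\in\cR\setminus\fp$ such that
\[
a_i=Ny(i)U_iV_i-V_i\partial U_i+U_i\partial V_i\in\fp\qquad(i\in I).
\]
Let $\fa$ consist of the nonzero $a_i$, and form $\rho_1$ from the $U_i$ and $V_i$. On $\Omega(\rho_1,\fa)$ the functions $c_i=u^{Ni}V_i/U_i$ are holomorphic and nowhere zero, and
\[
|c_i'/c_i|=|a_i|/|\beta U_iV_i|\le C.
\]
So the Laplacian of $\log\sum|c_i|^2$ is bounded. Moreover $\frac1{2N}\log\sum|c_i|^2$ differs from $\log\sum|u^i|$ by $O(\log(1/\rho_1))$, and $\log\rho_1$ is subharmonic. For a large constant $C'$ we may take
\[
h=-\frac1{2N}\log\sum|c_i|^2+C'(|z|^2-1+\log\rho_1).
\]

(b) In $\log\rho$, the only terms that need not be subharmonic are $-L\log\|Q\|$ with $Q\in\FF[\Gamma]$. Apply (a) to the exponents of these $Q$, with a common pair $(\rho_1,\fa)$. Replace each $-\log\|Q\|$ by the corresponding $h$ minus a constant, and add $\log\rho_1$. We obtain a subharmonic function $w_1$ on $\Omega(\rho_1,\fa)$ with
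\[
\log\rho+C\log\rho_1\le w_1\le\log\rho+\log\rho_1.
\]
On the boundary of this set in $Y_1$ we have $\rho_1=|\fa|$. So we can glue $w_1$ into the subharmonic function $\log|\fa|$. The result is the required $w$, because $|\fa|\ge\rho_1$ outside $\Omega(\rho_1,\fa)$.
\end{proof}

\section{A local GCD theorem}\label{gcd}

We keep the prime ideal $\fp$. The aim of this section is the following result.

\begin{theorem}\label{local}
For every $\eta>0$ there are a convex function $\gamma'$ with $\Lip\gamma'\le\eta$, a gauge $\rho$ and a set $\fa$ such that, for every datum, some subharmonic function $\Psi_{\rm in}$ on $\Omega(\rho,\fa)\cap Y_{20}$ satisfies
\[
\Theta+\gamma'+\log\rho\le\Psi_{\rm in}\le\Theta+\gamma'.
\]
\end{theorem}

\subsection{Sequences tending to $\fp$}
Fix a decreasing sequence of gauges $\rho_{(\nu)}$ that eventually lies below each gauge. Fix increasing finite sets $\fa_{(\nu)}$ with union $\fp\setminus\{0\}$, and a nonprincipal ultrafilter on the indices $\nu$. The words ``almost all'' refer to this ultrafilter. A \emph{sequence tending to $\fp$} is a sequence of data with points $z_\nu\in\Omega(\rho_{(\nu)},\fa_{(\nu)})$.

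Given such a sequence, consider in the ultrapower of $\CC$ the valuation ring
\[
\mathcal O=\{(c_\nu):\text{for some gauge $\rho$, }|c_\nu|\le1/\rho(z_\nu)\text{ for almost all }\nu\}.
\]
It contains $\CC$. Its maximal ideal $\fm$ consists of the $(c_\nu)$ such that, for every gauge $\rho$, we have $|c_\nu|\le\rho(z_\nu)$ for almost all $\nu$. Write $[s]=(s(z_\nu))$. This maps $\cR$ into $\mathcal O$, and the preimage of $\fm$ is exactly $\fp$.

Put $M_0=\{i\in\ZZ^n:[x^i]\in\mathcal O^*\}$ and $\Gamma_0=\Gamma\cap M_0$. Both groups are saturated. Evaluation induces a ring homomorphism $\cK[M_0]\to\mathcal O/\fm$. Let $\fP$ be its kernel, and put
\[
\fQ=\{s\in\cK[M_0]:\partial^js\in\fP\text{ for all }j\ge0\},\qquad\fQ_0=\fQ\cap\cK[\Gamma_0].
\]
The differential ideal $\fQ$ is prime, being the kernel of the Taylor homomorphism to $(\mathcal O/\fm)[[t]]$. The next lemma uses Kolchin's argument on exponentials \cite{Kolchin}, in place of Borel's lemma.

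\begin{lemma}\label{kolchin}
We have $\fP\cap\FF[\Gamma_0]=0$, $\fQ=\fQ_0\cK[M_0]$, and $\fQ\cap\FF[M_0]=0$.
\end{lemma}
\begin{proof}
Let $0\ne Q\in\FF[\Gamma_0]$. Then $\|Q\|$ defines a unit of $\mathcal O$, and $|Q|/\|Q\|$ is at least a gauge. So $[Q]$ is a unit, which is the first assertion.

The $\cK$-vector space $\fQ$ is spanned by its nonzero elements of minimal support. Let $s=\sum a_ix^i$ be one of them, multiplied by a unit so that $a_0=1$. Then $\partial s\in\fQ$ has smaller support, so $\partial s=0$. Thus $y(i)=-\partial a_i/a_i$ whenever $a_i\ne0$, and $s\in\fQ_0$. This proves the second assertion. The third follows from the first two by grouping monomials into cosets of $\Gamma_0$.
\end{proof}

\begin{proposition}\label{lower}
For every nonzero Laurent polynomial $P$ over $\FF$ there are $J\ge1$, $\rho$ and $\fa$ such that, for every datum, $\max_{j\le J}|\partial^jP|\ge\rho\|P\|$ on $\Omega(\rho,\fa)$.
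\end{proposition}
\begin{proof}
Otherwise there is a sequence tending to $\fp$ with $\max_{j\le\nu}|\partial^jP|<\rho_{(\nu)}\|P\|$ at $z_\nu$. Choose a monomial $x^i$ of $P$ that has the largest modulus at almost all $z_\nu$, and put $P_1=x^{-i}P$. By Leibniz's rule, $[\partial^jP_1]\in\fm$ for all $j$. The monomials of $P_1$ with exponents outside $M_0$ evaluate into $\fm$, and so do all their derivatives. The sum of the remaining terms is then a nonzero element of $\fQ\cap\FF[M_0]$. This contradicts Lemma \ref{kolchin}.
\end{proof}

\subsection{Auxiliary polynomials at multiple zeros}
Write $M_0=\Gamma_0\oplus M_1$ and choose a basis $b_1,\dots,b_d$ of $M_1$.

\begin{lemma}\label{aux}
Suppose that every $z_\nu$ is a multiple zero of $G(u)$. For each $\eta>0$ there are integers $k\ge1$ and $0\le m\le\eta k$, a finite set $I\subset\Gamma_0$, and an element $s\in\cR[M_0]$ with exponents in $I+\{\sum j_lb_l:0\le j_l\le m\}$, whose image in $\cK[M_0]$ satisfies
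\[
s\notin\fQ,\qquad\partial^js\in\fP\quad(0\le j<k).
\]
\end{lemma}
\begin{proof}
If $\fP\cap\cK[\Gamma_0]\ne\fQ_0$, take an element of the difference, clear denominators, and put $k=1$, $m=0$. So assume that $\fP\cap\cK[\Gamma_0]=\fQ_0$. Let $\cK_1$ be the fraction field of $\cK[\Gamma_0]/\fQ_0$. By Lemma \ref{kolchin}, it is a differential field containing $\FF(\Gamma_0)$, and $\cK_1[M_1]$ is a localization of $\cK[M_0]/\fQ$. The ideal $\fP$ extends to a prime $\fP_1$ of $\cK_1[M_1]$.

\smallskip\noindent\textbf{Claim.} The height of $\fP_1$ is at least two.

\smallskip
Suppose not. Coprime elements of $\FF[M_0]$ remain coprime in $\cK_1[M_1]$, so $\fP\cap\FF[M_0]$ has height at most one. Make a monomial change of variables so that $x_1,\dots,x_l$ correspond to a basis of $M_0$, and put $\xi_j=[x_j]$. Two monomials in $\xi$ have the same valuation only if their exponents differ by an element of $M_0$. If $\fP\cap\FF[M_0]=0$, the terms of least valuation in $G(\xi)$ cannot cancel, contrary to $G(\xi)=0$. Hence $\fP\cap\FF[M_0]=(P)$ with $P$ irreducible.

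After renumbering, the residues of $\xi_2,\dots,\xi_l$ are algebraically independent over $\FF$. For the same reason as above, $\xi_2,\dots,\xi_n$ are algebraically independent and the valuation is monomial in them. Since $G(\xi)=0$, the field $F=\FF(\xi)$ is finite over $\FF(\xi_2,\dots,\xi_n)$. For $j\ge2$, let $\theta_j$ be the derivations of $F$ dual to the forms $d\xi_j/\xi_j$. For $g\in F^*$, apply Lemma \ref{logbasis} on a smooth projective model where $g,\xi_2,\dots,\xi_n$ are units off a simple normal crossing divisor. It gives $\theta_jg/g\in\mathcal O$. As $P(\xi)\in\fm$, we obtain
\begin{equation}\label{thetaP}
\theta_j(P(\xi))\in\fm\qquad(j\ge2).
\end{equation}

Let $G_j$ and $P_j$ denote $x_j$ times the partial derivatives with respect to $x_j$, evaluated at $\xi$. Put $c_j=\theta_j\xi_1/\xi_1$ and $v_j=[\partial x_j/x_j]\in\mathcal O$. We have $G_1\ne0$, because $G$ is squarefree and $\xi$ is a generic point of a component of $\{G=0\}$ on which $x_2,\dots,x_n$ are independent. Differentiating $G(\xi)=0$ gives $G_j=-c_jG_1$. Since the zeros are multiple, $\sum_jv_jG_j=[\partial G]=0$. Hence $v_1=\sum_{j\ge2}c_jv_j$, and by \eqref{thetaP},
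\[
[\partial P]=\sum_{j\ge2}v_j(P_j+c_jP_1)=\sum_{j\ge2}v_j\theta_j(P(\xi))\in\fm.
\]

So $P$ and $\partial P$ lie in $\fP_1$. In $\cK_1[M_1]$ the element $P$ is nonzero and squarefree. Thus $\fP_1$ is generated by a simple factor $P_*$ of $P$, and $P_*\mid\partial P$ forces $P_*\mid\partial P_*$. Then $\fP_1$ is a differential ideal, so $P\in\fQ$. This contradicts Lemma \ref{kolchin} and proves the claim.

\smallskip
Let $\mathcal V_m\subset\cK_1[M_1]$ be the span of the monomials with exponents $\sum j_lb_l$, $0\le j_l\le m$. It has dimension $(m+1)^d$ and is stable under $\partial$. By the claim, its image modulo $\fP_1$ has dimension $O(m^{d-2})$. The sets
\[
\mathcal I_j=\{s:s,\partial s,\dots,\partial^{j-1}s\in\fP_1\}
\]
are ideals, and $s\mapsto\partial^js\bmod\fP_1$ is $\cK_1$-linear on $\mathcal I_j$, with kernel $\mathcal I_{j+1}$. So $\mathcal V_m\cap\mathcal I_k$ has codimension $O(km^{d-2})$ in $\mathcal V_m$. For $k=\lceil m/\eta\rceil$ and large $m$ it contains a nonzero element. Clear its denominators and lift it to $\cR[M_0]$.
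\end{proof}

To such an $s$ we attach the integer $k_s=k$, the set $I_s=I$, and
\[
\gamma_s(X)=m\sum_l\max(0,b_l\cdot X),\qquad\Pi_s=e^{\gamma_s}\sum_{i\in I_s}|u^i|.
\]
Then $\|s\|\le C\Pi_s$, and $\log\Pi_s$ is subharmonic and Lipschitz along the flow.

\begin{proposition}\label{finite}
Let $\eta>0$ and let $\rho_0$ be a gauge. There are a finite family of such polynomials $s$ with $\sum_s\Lip(\gamma_s)/k_s\le\eta$, a gauge $\rho$ and a set $\fa$ with the following property. For every datum and every multiple zero $e\in\Omega(\rho,\fa)\cap Y_{10}$ of $G(u)$, there are a member $s$ of the family and a radius $\tau$ with $\rho(e)\le\tau<\rho_0(e)$ such that
\begin{align}
\max\big(|s|,(2\tau)^{k_s}\Pi_s\big)(\phi_te)&\le\tau^{3k_s/4}\,\Pi_s(e)\qquad(|t|=\tau),\label{in}\\
\Me_{\rho_0(e)}\log|s|\,(e)&\ge\log\big(\tau^{k_s/4}\,\Pi_s(e)\big).\label{out}
\end{align}
\end{proposition}
\begin{proof}
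The rings $\cK[M_0]$ are countable and Noetherian. So only countably many pairs $(M_0,\fP)$ arise from sequences of multiple zeros tending to $\fp$. Enumerate them. For the $j$-th pair, $j\ge1$, choose $s$ by Lemma \ref{aux} with $\Lip(\gamma_s)/k_s\le2^{-j}\eta$. The conclusion of that lemma depends only on the pair.

Suppose that the proposition is false. Then for each $\nu$ it fails for the first $\nu$ polynomials, $\rho_{(\nu)}$ and $\fa_{(\nu)}$, at some multiple zero $z_\nu$. Let $s$ be the polynomial chosen for the pair arising from this sequence, and put $k=k_s$.

Both $\|s\|$ and $\Pi_s$ define units of $\mathcal O$. Some $[\partial^Js]$ is a unit, since $s\notin\fQ$. By \eqref{mean}, there is a gauge $\rho_2\le\rho_0$ such that
\[
\Me_{\rho_0(z_\nu)}\log|s|\,(z_\nu)\ge\log(\rho_2\Pi_s)(z_\nu)
\]
for almost all $\nu$. Put $\tau=\rho_2(z_\nu)^L$ with a fixed $L\ge4$. Then \eqref{out} holds.

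For $j<k$ we have $[\partial^js]\in\fm$, so $|\partial^js|\le\tau^k\Pi_s$ at almost all $z_\nu$. By Taylor's formula, the left side of \eqref{in} is at most $C\tau^k\Pi_s(z_\nu)$, where $C$ does not depend on $L$. Since $\tau\le100^{-L}$, a large $L$ gives \eqref{in}. Finally, $\rho_{(\nu)}\le\rho_2^L$ for large $\nu$. This contradicts the choice of $z_\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
By Proposition \ref{lower} and Lemma \ref{onevar}(b), there are $J$, $\rho_0$ and $\fa_0$ such that, for $z\in\Omega(\rho_0,\fa_0)\cap Y_{10}$,
\begin{equation}\label{valency}
\lambda_G^J(z)\le\log(1/\rho_0(z)),\quad\text{and $G(u)$ has at most $J$ zeros in }B(z,2\rho_0(z)),
\end{equation}
counted with multiplicity. Apply Proposition \ref{finite} with $\rho_0$ and $\eta/(8J)$. We may assume that $\rho\le\rho_0$ and $\fa\supset\fa_0$. Apply Lemma \ref{slow}(b) to $\rho$, enlarging $\fa$, to obtain $w$ and $\rho'$. The final gauge will be smaller than $\rho'$, so we may ignore data on which $\rho'$ vanishes identically.

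For each $s$ in the family, the function
\[
\psi_s=\max\big(\log|s|,\ k_sw+\log\Pi_s\big)
\]
is subharmonic on $Y_1$. Let $\mu_s$ be its Riesz measure. Since $\log\rho'\le w\le0$, on $Y_{10}$ we have
\begin{equation}\label{psi}
\log\Pi_s+k_s\log\rho'\le\psi_s\le\Av_2\psi_s\le\log\Pi_s+O(1).
\end{equation}

\emph{Counting the multiple zeros.}
Let $E$ be the set of multiple zeros of $G(u)$ in $\Omega(\rho,\fa)\cap Y_{10}$, with multiplicities $m_e$. Assign to each $e\in E$ a polynomial $s$ and a radius $\tau$ by Proposition \ref{finite}. For $|t|=\tau$, the Lipschitz bounds for $\rho$ and $|\fa|$ give $w(\phi_te)\le\log(2\tau)$. Hence \eqref{in} and \eqref{out} give
\[
\Me_{\rho_0(e)}\psi_s(e)-\Me_\tau\psi_s(e)\ge\tfrac12k_s\log(1/\tau).
\]
By Jensen's formula, $\mu_s(B(e,\rho_0(e)))\ge k_s/2$.

If several of the sets $B(e,\rho_0(e))$ have a common point, their centres lie in the double of the one with the largest radius. By \eqref{valency}, the sum of their $m_e$ is at most $J$. Therefore, for $z\in Y_{20}$,
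\[
\sum_{e\in E\cap B(z,1)}m_e\le\sum_s\frac{2J}{k_s}\,\mu_s(B(z,2)).
\]
Put $q_1(z)=\prod_{e\in E}(z-e)^{m_e-1}$. By \eqref{density}, the function
\begin{equation}\label{sub}
\sum_s\frac{8J}{k_s}\Av_2\psi_s-\Av_1\log|q_1|\quad\text{is subharmonic on }Y_{20}.
\end{equation}

\emph{Comparison with $\Theta$.}
Write $G(u)=pq_1q_2$. The function $q_2$ is holomorphic on $Y_1$ and has no zero in $\Omega(\rho,\fa)\cap Y_{10}$. Let $z\in\Omega(\rho^2,\fa)\cap Y_{20}$ and $\tau=\rho(z)^2$. By the Lipschitz bounds, the closure of $B(z,\tau)$ lies in $\Omega(\rho,\fa)\cap Y_{10}$. Circular means of subharmonic functions increase with the radius. So at $z$,
\begin{align*}
0\le\Av_1\log|q_2|-\log|q_2|&\le(\Me_1-\Me_\tau)\log|q_2|\\
&\le(\Me_1-\Me_\tau)\log|G(u)|\le C\log(1/\rho).
\end{align*}
The last step uses \eqref{mean} and \eqref{valency}. Integrating \eqref{mean} over the radius also gives $\Av_1\log|G(u)|=\log\|G\|+O(\log(1/\rho))$. Thus
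\begin{equation}\label{theta}
\Theta=-\Av_1\log|q_1|-\log|q_2|+O(\log(1/\rho))\quad\text{on }\Omega(\rho^2,\fa)\cap Y_{20}.
\end{equation}

Let $h_s$ be given by Lemma \ref{slow}(a) for $I_s$. Put $\gamma'=\sum_s(8J/k_s)\gamma_s$, so that $\Lip\gamma'\le\eta$, and put
\[
\Psi_0=\sum_s\frac{8J}{k_s}(\Av_2\psi_s+h_s)-\Av_1\log|q_1|-\log|q_2|.
\]
Take a sufficiently small gauge $\rho_3$ and enlarge $\fa$, without changing the functions already defined. By \eqref{sub}, $\Psi_0$ is subharmonic on $\Omega(\rho_3,\fa)\cap Y_{20}$. By \eqref{psi} and \eqref{theta}, $|\Psi_0-\Theta-\gamma'|\le\log(1/\rho_3)$ there.

Finally, apply Lemma \ref{slow}(b) to $\rho_3$, enlarging $\fa$ again, to obtain $w_3$ and $\rho_3'$. Then $\Psi_{\rm in}=\Psi_0+w_3$ has the required properties for any gauge below $\rho_3\rho_3'$. \qed

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{The ideal of admissible errors}
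Let $\mathcal P$ be the set of finite products of nonzero Laurent polynomials over $\FF$, each of which has its exponents in a subgroup of $\ZZ^n$ of rank less than $n$. Let $\gamma$ be convex and Lipschitz, and let $Q\in\mathcal P$. Define $\fg(\gamma,Q)\subset\cR$ to consist of $0$ and of all $U\ne0$ with the following property. There is a constant $c\ge20$ such that, for every datum, some subharmonic function $\Psi$ on $Y_c$ satisfies
\begin{equation}\label{good}
\Theta+\gamma-c(\lambda_\beta+\lambda_U+\lambda_Q)\le\Psi\le\Theta+\gamma.
\end{equation}
Adding a convex Lipschitz function $\gamma'$ to $\Psi$ shows that $\fg(\gamma,Q)\subset\fg(\gamma+\gamma',QQ')$ for $Q'\in\mathcal P$.

\begin{lemma}\label{ideal}
Let $0\ne U\in\fg(\gamma,Q)$ and $J,J'\ge0$. Then \eqref{good} can be achieved with $\lambda_U^{J'}$ and $\lambda_Q^J$ in place of $\lambda_U$ and $\lambda_Q$, for a larger $c$. Moreover, $\fg(\gamma,Q)$ is a radical differential ideal.
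\end{lemma}
\begin{proof}
Replace $\Psi$ by $\Me_\delta\Psi$ minus a constant. The first assertion follows from Lemma \ref{lip} and \eqref{mean}, since $\Me_\delta\lambda_\beta=\lambda_\beta\ge\log(1/\delta)$.

Since $\lambda_U^1\le\lambda_{\partial U}+O(1)$ when $\partial U\ne0$, the set is stable under $\partial$. Since $\lambda_{UV}=\lambda_U+\lambda_V+O(1)$, it is stable under multiplication by $\cR$ and under extraction of roots. For sums, take the maximum of the two functions $\Psi$ and use $\min(\lambda_U,\lambda_V)\le\lambda_{U+V}+O(1)$.
\end{proof}

\begin{proposition}\label{unit}
For every $\epsilon>0$ there are a convex function $\gamma$ with $\Lip\gamma<\epsilon$ and $Q\in\mathcal P$ such that $1\in\fg(\gamma,Q)$.
\end{proposition}
\begin{proof}
By Theorem \ref{RR}, the family of ideals $\fg(\gamma,Q)$ with $\Lip\gamma<\epsilon$ has a maximal member $\fg=\fg(\gamma,Q)$. Suppose that $\fg\ne\cR$. Write $\fg$ as an irredundant finite intersection of prime differential ideals, and let $\fp$ be one of them. There is $V\notin\fp$ with $V\fp\subset\fg$. We use the notation of Sections \ref{discs} and \ref{gcd} for this $\fp$.

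\emph{The inner function.}
First suppose that $\Gamma\ne\ZZ^n$. Apply Theorem \ref{local} with $\eta<\epsilon-\Lip\gamma$, and apply Proposition \ref{lower} to $Q$. After decreasing $\rho$ and enlarging $\fa$, we have $\lambda_\beta+\lambda_V\le\log(1/\rho)$ everywhere, and
\begin{equation}\label{inner}
\Theta+\gamma'+\log\rho\le\Psi_{\rm in}\le\Theta+\gamma',\qquad\lambda_Q^J\le\log(1/\rho)
\end{equation}
on $\Omega(\rho,\fa)\cap Y_{20}$. The Laurent polynomials used in $\rho$ belong to $\mathcal P$.

If $\Gamma=\ZZ^n$, we obtain the same conclusions directly. Take $\gamma'=0$, $J=0$ and $\Psi_{\rm in}=\Av_1\log|p|+h-C$, where $h$ comes from Lemma \ref{slow}(a) for the exponents of $G$. Form $\rho$ from $Q$, $V$ and the elements of $\cR$ used in that lemma.

In both cases, apply Lemma \ref{slow}(b) to $\rho$ and enlarge $\fa$ accordingly. On $\Omega=\Omega(\rho,\fa)$ we then have $\log\rho'\le w\le\log\rho$.

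\emph{The outer function.}
For each $a\in\fa$ we have $Va\in\fg$. Take the maximum of the functions given by Lemma \ref{ideal} for these elements, or $-\infty$ if $\fa$ is empty. This is a subharmonic function $\Psi_{\rm out}$ on some $Y_c$, with
\begin{equation}\label{outer}
\Theta+\gamma-c\Big(\lambda_\beta+\lambda_V+\log\frac1{|\fa|}+\lambda_Q^J\Big)\le\Psi_{\rm out}\le\Theta+\gamma.
\end{equation}

\emph{Gluing.}
At a boundary point of $\Omega$ in $Y_c$ we have $|\fa|=\rho$, and the last inequality of \eqref{inner} holds by continuity. So $\Psi_{\rm out}\ge\Theta+\gamma+3c\log\rho$ at such a point. Inside $\Omega\cap Y_c$,
\[
\Psi_{\rm in}+\gamma+3cw\le\Theta+\gamma+\gamma'+3c\log\rho,
\]
and the right side is continuous on $Y_c$ with values in $[-\infty,\infty)$. We can therefore glue $\Psi_{\rm in}+\gamma+3cw$ into $\Psi_{\rm out}+\gamma'$. Call the result $\Psi$. Using \eqref{inner} in $\Omega$, and \eqref{outer} with $|\fa|\ge\rho$ outside $\Omega$, we obtain
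\[
\Theta+\gamma+\gamma'-C\big(\log(1/\rho')+\lambda_Q\big)\le\Psi\le\Theta+\gamma+\gamma'\quad\text{on }Y_c.
\]

Let $U$ be the product of the elements of $\cR\setminus\fp$ used in $\rho'$, and let $Q'\in\mathcal P$ be the product of the Laurent polynomials used in it. We have shown that $U\in\fg(\gamma+\gamma',QQ')$. Since $U\notin\fp$, this ideal strictly contains $\fg$. As $\Lip(\gamma+\gamma')<\epsilon$, this contradicts maximality.
\end{proof}

\subsection{A general theorem}
Let $f$ be a disc in $\PP^n$, and put $u_i=f_i/f_0$. Choose a meromorphic function $g$ such that the functions $gu^i$, for $i$ an exponent of $G$, are holomorphic without common zeros. Let $T_f^G(r)$ be the mean of $\log(|g|\,\|G\|)$ on $|z|=r$ minus its value at $0$. Let $N_f^*(r)$ be the counting function of the distinct zeros of $G(u)$ outside $f^{-1}(H)$.

\begin{theorem}\label{general}
For every $\epsilon>0$ there are $C$ and $Q\in\mathcal P$ such that, with $Z=H\cup\{GQ=0\}$,
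\[
T_f^G(r)\le N_f^*(r)+\epsilon T_f(r)+C\cE_f(r,R)
\]
for all $0<r<R$ and all $f$ holomorphic near $|z|\le R$ with $f(0)\notin Z$.
\end{theorem}
\begin{proof}
Replacing $R$ by $\min(R,2r)$ and rescaling, we may assume that $R=1$ and $r\ge1/2$. Put $\epsilon_1=\epsilon/(n+1)$. Take $\gamma$, $Q$ and $c$ from Proposition \ref{unit} for $\epsilon_1$, and normalize $\gamma$ to vanish at the origin of $\mathbb R^n$. Take the datum of Lemma \ref{datum}, and let $\Psi$ satisfy \eqref{good} with $U=1$. By \eqref{logu}, $|\gamma|\le\epsilon_1\lambda_H\circ f$. Hence the function
\[
v=\Psi-\log|g|+\epsilon_1\log|f_0\cdots f_n|,
\]
which is subharmonic on $Y_c$, satisfies
\begin{equation}\label{v}
v\le\Av_1\log|p|-\log(|g|\,\|G\|)+\epsilon\log\|\mathbf f\|.
\end{equation}
The right side is bounded above near $S$, so $v$ extends subharmonically across $S$. At $z=0$ the two sides of \eqref{v} differ by at most
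\[
c(\lambda_\beta+\lambda_Q)(0)+2\epsilon_1\lambda_H(f(0))\le C\cE_f(r,1).
\]

We have $\Av_1\log|p|(0)\ge\log|p(0)|$. For each zero $e$ of $p$,
\[
\Av_1\log|\cdot-e|\,(z)\le\log(|z-e|+\delta)\le\log|z-e|+(\delta/|z-e|)^{1/2}.
\]
Since $\deg p\le\delta^{-1/2}$, the mean of $\Av_1\log|p|$ on $|z|=r$ is at most $\log|p(0)|+N_f^*(r)+O(1)$. The sub-mean value inequality for $v$ on this circle now gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{general} to $G(1,x_1,\dots,x_n)$. By general position, $G$ contains every monomial $x_i^{\deg G}$. So we may take $g=f_0^{\deg G}$, and $T_f^G=(\deg G)T_f+O(1)$. Since $N_f^*(r)\le N_f^{(1)}(D_G,r)$, this gives (ii). Assertion (i) follows from (ii) and \eqref{fmt}. Each factor of $Q$ has its exponents in a subgroup of rank less than $n$, so it is invariant under a subtorus of positive dimension.
\end{proof}

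\section{Proof of Theorem \ref{pairs}, Theorem \ref{orbP} and Theorem \ref{orbX}}\label{others}

\subsection{Proof of Theorem \ref{pairs}}
As in \cite{GW}, we detect ramification by multiple zeros. The units $x_1,\dots,x_n$ define a dominant, generically finite morphism $\pi:X\setminus D_0\to\GG_m^n$. The form $\bigwedge dx_j/x_j$ is a nonzero section of $K_X+D$. Let $\Sigma$ be its zero divisor. We may assume that $\Sigma\ne0$.

We first find a squarefree Laurent polynomial $G$ with
\begin{equation}\label{sigma}
\lambda_\Sigma\le C_1\lambda_G\circ\pi+O(1),\qquad\text{where }\lambda_G=\log(\|G\|/|G|).
\end{equation}
For a nonzero Laurent polynomial $P$, let $W_P$ be the set of valuations of $\CC(X)/\CC$ at which $P$ has larger value than the least value of its monomials. Then $W_{PP'}=W_P\cup W_{P'}$. The space of valuations is compact in the constructible topology (see \cite[Chapter VI, \S17]{ZS}), and each $W_P$ is open. The valuations centred in $\Sigma$ form a closed set, and by Lemma \ref{logbasis} none of them is monomial. So they all lie in a single $W_G$, with $G$ squarefree.

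Choose a birational morphism $X'\to X$, with $X'$ smooth and projective, such that the monomials of $G$ define a morphism from $X'$ to a projective space. On $X'$, the function $\lambda_G\circ\pi$ is a Weil function of an effective divisor $E_G$, and $W_G$ is the set of valuations centred in $E_G$. Every point of $X'$ is the centre of a valuation. Hence the pullback of $\Sigma$ is supported in $E_G$, which gives \eqref{sigma}.

Let $\Sigma_j\not\subset D_0$ be a component of $\Sigma$. By \eqref{sigma}, $G\circ\pi$ vanishes on it. There are three cases.
\begin{itemize}
\item If $\pi$ contracts $\Sigma_j$, we multiply $G$ by new irreducible factors vanishing on its image, so that $G\circ\pi$ vanishes at least twice along $\Sigma_j$. This preserves \eqref{sigma}.
\item If $\pi$ is ramified along $\Sigma_j$ without contracting it, then $G\circ\pi$ already vanishes at least twice along $\Sigma_j$.
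\item Otherwise $\pi$ is generically \'etale along $\Sigma_j$. Then $\Sigma_j$ is a component of $D$ and has multiplicity one in $\Sigma$.
\end{itemize}

Apply Theorem \ref{general} to $G$, with a small $\epsilon'$, and to the holomorphic extension $\tilde f$ of $\pi\circ f$. Let $Z$ contain $D$, $\Sigma$, the preimage of the exceptional set, and the base locus of a system of sections of a power of $A$ defining $\pi$. Then $T_{\tilde f}\le C_2T_{A,f}+C\Lambda_Z(f(0))$, with $C_2$ independent of $\epsilon'$. Also $\tilde f^{-1}(H)\subset f^{-1}(D_0)$, so $\cE_{\tilde f}\le C\cE_f$.

Put $\sigma=gG(u)$, and let $N_\sigma$ be the counting function of its zeros. By Jensen's formula and Theorem \ref{general},
\[
\Xi:=\int_0^{2\pi}\lambda_G(u(re^{i\theta}))\frac{d\theta}{2\pi}+N_\sigma(r)-N^*_{\tilde f}(r)\le\epsilon'C_2T_{A,f}(r)+C\cE_f(r,R).
\]
By \eqref{sigma}, $\ord_zf^*\Sigma\le C_1\ord_z\sigma$. At a multiple zero of $\sigma$ this is at most $2C_1(\ord_z\sigma-1)$. At a simple zero with $f(z)\notin D_0$, the three cases show that $\ord_zf^*\Sigma\le\min(1,\ord_zf^*D)$. Therefore
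\[
m_f(\Sigma,r)+N_f(\Sigma,r)\le N_f^{(1)}(D,r)+2C_1\Xi+C_1N_f^{(1)}(D_0,r)+O(1).
\]
Since $\Sigma\sim K_X+D$, the theorem follows from \eqref{fmt} with $\epsilon'=\epsilon/(2C_1C_2)$. \qed

\subsection{Proof of Theorem \ref{orbP} and Theorem \ref{orbX}}
Let $f$ be an orbifold disc with $f(0)\notin Z$, and let $T$ be its characteristic function for a very ample class $A$. We first show that
\begin{equation}\label{TE}
T(r)\le C\cE_f(r,R)\qquad(0<r<R<1),
\end{equation}
with $C$ and $Z$ independent of $\ell$.

In Theorem \ref{orbP}, let $G$ define $\Supp\Delta_0$. Every zero of $G(\mathbf f)$ is multiple, so
\[
N_f^{(1)}(D_G,r)\le\tfrac12(\deg G)T_f(r)+C\Lambda_Z(f(0)).
\]
Theorem \ref{main}(ii) with $\epsilon=1/4$ gives \eqref{TE}.

In Theorem \ref{orbX}, put $D=D_0+\Supp\Delta_0$. By \eqref{fmt} and the multiplicity conditions along $\Delta_0$,
\[
T_{K_X+D_0+\Delta_0,f}(r)\le T_{K_X+D,f}(r)-N_f^{(1)}(D,r)+N_f^{(1)}(D_0,r)+C\Lambda_Z(f(0)).
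\]
Write $b(K_X+D_0+\Delta_0)\sim A+E$ with $b\ge1$ and $E$ effective, and include $E$ in $Z$. Then $T(r)\le bT_{K_X+D_0+\Delta_0,f}(r)+C\Lambda_Z(f(0))$. Theorem \ref{pairs} with $\epsilon=1/(2b)$ gives \eqref{TE}.

In both cases, the counting term of $\cE_f$ is at most $C\ell^{-1}(T(R)+\Lambda_Z(f(0)))$. So for large $\ell$,
\[
T(r)\le\tfrac12T(R)+C\Big(\Lambda_Z(f(0))+\log\frac1{R-r}\Big).
\]
Iterate this along $r_j=\frac34-2^{-j-2}$, $j\ge0$. Since $T(3/4)$ is finite, we obtain $T(1/2)\le C\Lambda_Z(f(0))$. Now \eqref{deriv} gives Landau's estimate. \qed

\subsection{Remarks on entire curves and on the error term}\label{remarks}
Let $f:\CC\to\PP^n$ be nonconstant, with multiplicities at least $\ell$ along the $H_i$, and suppose that $f(z_0)\notin Z$. Apply Theorem \ref{main}, with radii $1$ and $1+h$, to the composition of $f$ with a M\"obius map taking the unit disc onto $|z|<r$ and $0$ to $z_0$. For large $r$ and $h\le1/2$, the larger disc maps into $|z|\le r(1+3h)$. Outside a fixed disc, the Green functions of $|z|<r$ with poles $0$ and $z_0$ have ratio $1+O(1/\log r)$. So the change of centre alters the Nevanlinna functions by $o(T_f(r))$.

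Take $h=1/2$ if $f$ is rational, and $h=1/(rT_f(r))$ otherwise. By Borel's growth lemma, the error term is at most $(C/\ell+o(1))T_f(r)$ outside a set of radii of finite measure. For large $\ell$ this gives the inequalities of \cite[Theorem 1.4]{GW} and \cite[Main Theorem]{RW}.

Finally, let $G=x_0+x_1+x_2$, and let $Z$ be any set for which (ii) holds with $\epsilon=1/2$. Choose $a$ with $|a|=1$ such that the line $x_2=ax_0$ is not contained in $Z$. For large $M$, consider
\[
f_M(z)=[1:e^{-M}-1:ae^{Mz}].
\]
On the unit disc this map omits $H$ and $D_G$. We have $T_{f_M}(r)=Mr/\pi+O(1)$ and $\Lambda_Z(f_M(0))=O(M)$. Hence the term $\Lambda_Z(f(0))$ in \eqref{err} cannot be replaced by one of smaller order.

\end{document}
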